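\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\div}{\mathop{\mathrm{div}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{A Liouville theorem for three-dimensional Navier-Stokes flows with coplanar vorticity and its application to a regularity criterion in one vorticity component}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a bounded mild ancient solution of type I to the three-dimensional Navier-Stokes equations is zero if its vorticity takes values in a plane at each time. In the half space with the no-slip boundary condition, it is enough that one tangential component of the vorticity has a sign. No symmetry is assumed. It follows that a single vorticity component controls type I blow-up, and that in the whole space the continuous alignment condition can be weakened to approximate coplanarity. We also show, with no type I assumption, that a finite energy flow in the whole space cannot blow up if one vorticity component vanishes identically.
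\end{abstract}

\section{Introduction}

We consider ancient solutions to the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_t u+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \div u=0\qquad\text{in }(-\infty,0)\times\Omega,
\end{equation}
where $\Omega$ is $\R^3$ or the half space $\R^3_+=\{x_2>0\}$. In the second case we impose the no-slip condition
\begin{equation}\label{noslip}
u=0\qquad\text{on }(-\infty,0)\times\partial\Omega .
\end{equation}
We write $x=(x',x_3)$ and $\omega=\curl u$. With this choice of the wall, $\omega_3=\partial_1u_2-\partial_2u_1$ is a tangential component of the vorticity. For flows in the half plane it is the usual scalar vorticity.

Rescaling a solution near its blow-up time produces a nonzero bounded ancient solution which is {\it mild}, that is, it solves the integral equation associated with the Stokes semigroup. Such solutions are conjectured to be constant \cite{KNSS,SS}, and this would exclude type I blow-up. In $\R^3$ the conjecture holds for planar flows and for axisymmetric flows without swirl \cite{KNSS}. In the half plane, Giga, Hsu and Maekawa \cite{GHM} proved it for flows with type I decay in time and nonnegative vorticity, and Seregin \cite{Se2} proved it for flows of bounded energy.

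The planar theorems were used in \cite{GM,GHM} to exclude type I blow-up when the vorticity direction is uniformly continuous; see \cite{BP} for localized versions. That hypothesis makes {\it two} components of the vorticity vanish in the blow-up limit. Likewise, the criterion of Chae and Choe \cite{CC} asks for the critical integrability of two components. Whether {\it one} component suffices is a well-known open problem; see for instance \cite{NP}. The difficulty is that the condition $\omega_3=0$ does not reduce the number of variables and does not switch off vortex stretching. To our knowledge, the problem has been open even for type I blow-up, and even when $\omega_3$ vanishes identically. We settle these two cases.

We use the general notion of type I from \cite{AB1,BP}. For $x\in\overline\Omega$ put $B_r(x)=\{y\in\Omega:|y-x|<r\}$. For a cylinder $Q=(t-r^2,t)\times B_r(x)$ put
\[
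\mathcal E(Q)=\frac1r\sup_{t-r^2<s<t}\int_{B_r(x)}|u(s)|^2+\frac1r\iint_Q|\nabla u|^2+\frac1{r^2}\iint_Q|p-{\rm Avg}_{B_r(x)}p|^{3/2}.
\]
Our main result is the following.

\begin{thm}\label{thm.1}
Let $(u,p)$ be a solution to \eqref{NS}-\eqref{noslip} with the following properties.

\smallskip
\noindent{\rm (L1)} $u$ is bounded and mild.

\noindent{\rm (L2)} $\sup_Q\mathcal E(Q)<\infty$, where $Q$ runs over all cylinders in $(-\infty,0)\times\Omega$.

\noindent{\rm (L3)} If $\Omega=\R^3$, then for each $t<0$ there is a unit vector $e(t)$ with $\omega(t,\cdot)\cdot e(t)\equiv0$. If $\Omega=\R^3_+$, then $\omega_3\ge0$.

\smallskip
\noindent Then $u\equiv0$.
\end{thm}

The half space statement is a three-dimensional counterpart of the Liouville theorem of \cite{GHM}, with (L2) in place of the pointwise decay in time assumed there. Nothing is required of $\omega_1$ and $\omega_2$.

The proof rests on a new scale-invariant a priori estimate. If $\omega_3=0$, then $\omega=\curl(\chi e_3)$ for a scalar function $\chi$. The vortex lines are the level curves of $\chi$ in the horizontal planes, and differences of $\chi$ measure vorticity flux. We prove two claims.

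\smallskip
\noindent Claim 1: After a rotation $\omega_3\equiv0$. In the half space the vorticity then satisfies the {\it local} boundary conditions $\omega_2=\partial_2\omega_1=0$.

\noindent Claim 2: The integral $\int_\R\osc_{x'}\chi(t,x',x_3)\dd x_3$ is bounded in $t$.
\smallskip

\noindent The theorem follows from these claims by rescaling and backward uniqueness.

Claim 2 is the heart of the matter. For axisymmetric flows without swirl it follows from the known monotonicity of the total flux $\iint|\omega_\theta|\dd r\dd x_3$ (see \cite{GS}). Without symmetry, vortex lines may reconnect at saddle points of $\chi$, and the resulting change of flux has no evident sign. However, the equation for $\omega_3$ forces $u_3$ to be constant along vortex lines. By analyticity, $(\chi,u_3)$ then maps each horizontal plane into a {\it single} curve, which does not branch at saddle points. We show that the variation of $\chi$ along this curve is a subsolution of a one-dimensional conservation law with diffusion.

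As an application we obtain the following criterion. Here $\xi=\omega/|\omega|$.

\begin{thm}\label{thm.2}
For every $M>0$ there is $\delta>0$ with the following property. Let $u$ be a mild solution in $(0,T)\times\Omega$ which is bounded in $(0,T')\times\Omega$ for each $T'<T$. Assume that
\begin{equation}\label{typeI}
\mathcal E(Q)\le M\qquad\text{for all cylinders }Q\subset(T/2,T)\times\Omega,
\end{equation}
and that one of the following conditions holds.

\smallskip
\noindent{\rm (a)} $|\omega_3|\le\delta|\omega|+g$ in $(T/2,T)\times\Omega$, where $g\in L^s(T/2,T;L^q(\Omega))$ with $\frac2s+\frac3q=2$ and $1\le s<\infty$.

\noindent{\rm (b)} $\Omega=\R^3$, and there are $d,\rho>0$ such that
\[
\big|\det\big(\xi(t,x),\xi(t,y),\xi(t,z)\big)\big|\le\delta
\]
whenever $|x-y|,|x-z|<\rho$ and $|\omega(t,\cdot)|>d$ at $x$, $y$ and $z$.

\smallskip
\noindent Then $u$ is bounded in $(0,T)\times\Omega$.
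\end{thm}

For finite energy solutions, \eqref{typeI} follows from the rate $\|u(t)\|_\infty\le C(T-t)^{-1/2}$; see \cite[Lemma 2.5]{AB1} and \cite{BP}. The choice $g=|\omega_3|$ in (a) gives the one-component version of the Chae-Choe criterion for type I blow-up. It holds up to a no-slip wall.

Geometric criteria go back to Constantin and Fefferman \cite{CF}. Condition (b) is weaker than the continuous alignment condition of \cite{GM}: the direction may oscillate arbitrarily along a great circle, and the circle may change arbitrarily in time. Lei, Ren and Tian \cite{LRT} proved interior regularity, with no type I assumption, when $\xi$ stays {\it away} from a fixed great circle. Theorem \ref{thm.2} treats the opposite situation, where $\xi$ stays {\it near} one.

When the vorticity is exactly coplanar, our flux estimate itself supplies the type I bound.

\begin{thm}\label{thm.3}
Let $u$ be a mild solution in $(0,T)\times\R^3$ with initial data in $L^2\cap L^\infty$, bounded in $(0,T')\times\R^3$ for each $T'<T$. Assume that for each $t$ there is a unit vector $e(t)$ with $\omega(t,\cdot)\cdot e(t)\equiv0$. Then $u$ is bounded in $(0,T)\times\R^3$.
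\end{thm}

We do not know whether \eqref{typeI} can be removed from Theorem \ref{thm.2}. We also do not treat the vorticity component normal to the wall. That case contains axisymmetric flows without swirl in the half space, whose regularity is listed as open in \cite{BP}.

Several ideas come from earlier work. Controlling an absolute vorticity flux inside a regular shell, with the help of a vorticity field whose sign has been flipped, is due to \cite{LRT}. There the flux is taken through horizontal planes, so it is zero in our situation. We use the blow-down procedure of Albritton and Barker \cite{AB1} and the backward uniqueness argument of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. Testing a nonnegative vorticity against the Poisson kernel is taken from \cite{GHM}. Lemma \ref{lem.local} is a real version, with parameters, of the factorization of holomorphic first integrals (cf.\ \cite{MM}).

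Section \ref{sec.flux} establishes the flux inequality. Theorem \ref{thm.1} is proved in Section \ref{sec.liouville}, where Claims 1 and 2 appear as Lemmas \ref{lem.claim1} and \ref{lem.claim2}. Theorems \ref{thm.2} and \ref{thm.3} are proved in Section \ref{sec.criterion}.

\section{Vorticity flux for flows with horizontal vorticity}\label{sec.flux}

Let $O\subset\R^2$ be open and convex, and let $P$ be an open rectangle in the plane of the parameters $y=(t,x_3)$. In this section $u=(u',w)$ is a real analytic solution of the Navier-Stokes equations for $(x',y)\in O\times P$, and $\omega_3=0$. The symbols $d$, $\nabla'$ and $\Delta'$ refer to $x'$ only.

Since $\div\omega=0$, there is an analytic function $\chi$ with $\omega=\curl(\chi e_3)=(\partial_2\chi,-\partial_1\chi,0)$. We normalize $\chi$ to vanish at one fixed $x'$. The vorticity equation is
\[
\partial_t\omega-\Delta\omega=\curl(u\times\omega),\qquad u\times\omega=(w\partial_1\chi,\ w\partial_2\chi,\ -u'\cdot\nabla'\chi).
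\]
Its third component reads $dw\wedge d\chi=0$. Hence $w\,d\chi=dG$ for an analytic function $G$, and $u\times\omega=\nabla G-(\partial_3G+u'\cdot\nabla'\chi)e_3$. The first two components then give
\begin{equation}\label{eq.chi}
\partial_t\chi+\partial_3G-\partial_3^2\chi=\Delta'\chi-u'\cdot\nabla'\chi+f(y)
\end{equation}
with a function $f$ independent of $x'$. Our goal is the following inequality.

\begin{prop}\label{prop.flux}
Let $D\subset O$ be compact and convex with nonempty interior. There are continuous functions $V$ and $H$ on $P$ such that, for each $y$,
\begin{equation}\label{VH}
\osc_D\chi\le V\le(\diam D)\max_D|\omega|,\qquad |H|\le V\max_D|w|,
\end{equation}
and, in the sense of distributions on $P$,
\begin{equation}\label{flux}
\partial_tV+\partial_3H-\partial_3^2V\le S:=2\max_{\partial D}\big(|\partial_2\omega_1-\partial_1\omega_2|+|u||\omega|\big).
\end{equation}
\end{prop}

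If $w$ were a function of $\chi$ on each plane, we could take $V=\osc_D\chi$. In general we must first unfold $\chi$ along certain curves of critical points. Let
\[
Z=\{y\in P:\chi(\cdot,y)\text{ is constant}\},
\]
a relatively closed subset of $P$.

\begin{lem}\label{lem.local}
Let $x_0'\in O$ and $y_0\in P\setminus Z$. There are discs $U\ni x_0'$ and $N\ni y_0$, an open interval $I$, and analytic maps $h:U\times N\to I$ and $\gamma=(a,b):I\times N\to\R^2$ such that
\[
(\chi,w)(x',y)=\gamma(h(x',y),y),
\]
and $\gamma(\cdot,y)$ is locally injective for all $y$ in an open dense subset of $N$.
\end{lem}

\begin{proof}
After translations, $x_0'=0$, $y_0=0$, and $\chi$, $w$ vanish at the origin. After an analytic change of the variables $x'$ we have $\chi(\tau,0,0)=\pm\tau^n$ for some $n\ge1$, where $\tau=x_1$.

Braces denote rings of convergent real power series, which are integrally closed. Let $F$ be the ring of all $g\in\R\{x',y\}$ with $dg\wedge d\chi=0$. It contains $w$ and $A=\R\{\chi,y\}$. Near a point where $\partial_1\chi\ne0$, each $g\in F$ is a function of $(\chi,y)$. Hence the restriction to $x_2=0$ is injective on $F$, and we may regard $F$ as a subring of $B=\R\{\tau,y\}$. By the Weierstrass theorem, $B$ is a free $A$-module with basis $1,\tau,\dots,\tau^{n-1}$.

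Let $K$ be the fraction field of $A[w]$, and let $R$ be the integral closure of $A$ in $K$. An element of $R$ belongs to $\R\{x',y\}$ and is a quotient of elements of $F$, so it belongs to $F$. Thus $A[w]\subset R\subset F\subset B$.

The minimal polynomial $m(X)$ of $\tau$ over $K$ has degree $k=[\Frac B:K]$ and coefficients in $R$. Let $h\in R$ be its constant term. The polynomial $m$ divides, in $R[X]$, the monic polynomial of degree $n$ over $A$ which annihilates $\tau$. At $y=0$ the latter is $X^n-\tau^n$. So at $y=0$ the polynomial $m$ is a product of $k$ factors $X-\zeta\tau$ with $\zeta^n=1$. This shows that $h(\tau,0,0)=c\tau^k$ with $c\neq0$. Consequently $B$ is free of rank $k$ over $\R\{h,y\}$.

Since $h$ is integral over $A$, Weierstrass division gives $\R\{h,y\}\subset A[h]\subset R$. Comparing degrees, we find $\Frac\R\{h,y\}=K$. As $R\subset B$ is integral over $\R\{h,y\}$, it follows that $R=\R\{h,y\}$. Therefore $\chi=a(h,y)$ and $w=b(h,y)$ with analytic $a$ and $b$.

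Finally, $h\in K=(\Frac A)[w]$ gives an identity
\[
q(a(\eta,y),y)\,\eta=\sum_{j<n}q_j(a(\eta,y),y)\,b(\eta,y)^j
\]
with analytic $q,q_j$ and $q\not\equiv0$. Choose $I$, $U$ and $N\subset P\setminus Z$ so small that all these identities hold there. For $y$ in an open dense subset of $N$ we have $q(\cdot,y)\not\equiv0$. For such $y$ the value $\gamma(\eta,y)$ determines $\eta$, except at the isolated zeros of $q(a(\cdot,y),y)$. Hence $\gamma(\cdot,y)$ is locally injective.
\end{proof}

To glue these factorizations we use a standard property of analytic arcs.

\smallskip
\noindent(A) {\it Let $\gamma_1,\gamma_2:(\R,0)\to\R^2$ be injective analytic germs. Suppose that $\gamma_1(\eta_l)=\gamma_2(\tilde\eta_l)$ for some sequences $0\ne\eta_l\to0$ and $\tilde\eta_l\to0$. Then $\gamma_2=\gamma_1\circ\varphi$ for a germ of a homeomorphism $\varphi$.}
\smallskip

\noindent Indeed, the complexified images are irreducible curve germs with infinitely many common points, so they coincide. Both maps factor through a real Puiseux parametrization of this curve. The two factors are injective real germs, hence local homeomorphisms.

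Call a plane curve $c$, defined on an open interval, {\it admissible} if locally $c=\gamma\circ s^{-1}$, where $\gamma=(a,b)$ is analytic and injective, $a$ is not constant, and $s$ is a primitive of $|a'|$ or of $-|a'|$. Thus $c$ is parametrized by the variation of its first coordinate. By (A), two admissible curves which agree on one side of a common interior point of their domains agree near that point. So every admissible curve has a unique maximal admissible extension.

For two given points $x',\tilde x'$ we write $[g]=g(\tilde x',y)-g(x',y)$.

\begin{lem}\label{lem.global}
Let $y_0\in P\setminus Z$. There are a disc $N\ni y_0$, an integer $n_0$, and Lipschitz functions $\sigma,\Theta$ on $D\times N$ such that the following holds for every $y\in N$.

\smallskip
\noindent{\rm (i)} $\sigma(\cdot,y)$ is of class $C^1$, $|d\sigma|=|d\chi|$ and $d\Theta=w\,d\sigma$.

\noindent{\rm (ii)} $\chi=\alpha(\sigma)$ on $D$, where $\alpha=\alpha_y$ is continuous and piecewise linear, with slopes $\pm1$ and at most $n_0$ corners.

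\noindent{\rm (iii)} For any two points of $D$ and $\epsilon\in\{0,1,-1\}$,
\[
\big|[\Theta-\epsilon G]\big|\le\big|[\sigma-\epsilon\chi]\big|\max_D|w|.
\]
Moreover, the forms $d\sigma$ constructed from different points $y_0$ agree up to sign for the parameters common to both.
\end{lem}

\begin{proof}
Cover $D$ by finitely many discs $U_j$ from Lemma \ref{lem.local}, with a common $N\subset P\setminus Z$. We may assume that $h_j$ and $\gamma_j=(a_j,b_j)$ have bounded derivatives. By the Weierstrass theorem we may also assume that the number of zeros of $\partial_\eta a_j(\cdot,y)$ is bounded for $y\in N$. Let $N'$ be an open dense subset of $N$ on which all the $\gamma_j(\cdot,y)$ are locally injective. The forms
\[
\theta_j=|\partial_\eta a_j|(h_j,y)\,dh_j
\]
are Lipschitz in $(x',y)$ and satisfy $|\theta_j|=|d\chi|$. Both $\theta_j$ and $w\theta_j$ are exact on $U_j$.

Let $y\in N'$. By (A), near each point of $U_j\cap U_k$ the functions $h_j$ and $h_k$ differ by a monotone change of parameter which carries $\gamma_j$ to $\gamma_k$. Such a change preserves the variation of the first coordinate. Hence $\theta_j=\pm\theta_k$ near that point. Since $d\chi\ne0$ on a dense set, the sign is constant on the connected set $U_j\cap U_k$.

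The sets of $y\in N$ for which $\theta_j=\theta_k$, respectively $\theta_j=-\theta_k$, on $U_j\cap U_k$ are closed and disjoint, and together they contain $N'$. So one of them is all of $N$. The resulting signs form a cocycle. As $D$ is simply connected, we can replace some of the $h_j$ by $-h_j$ so that the $\theta_j$ patch to a closed form $\theta$ on $D$. Let $\sigma$ and $\Theta$ be the primitives of $\theta$ and $w\theta$ which vanish at a fixed point of $D$. This gives (i). The same comparison of charts proves the last assertion of the lemma.

On $U_j\cap D$ we have $\sigma=s_j(h_j)$, where $s_j$ is a primitive of $|\partial_\eta a_j(\cdot,y)|$. Hence $(\chi,w)=c_j(\sigma)$ there, with $c_j=\gamma_j\circ s_j^{-1}$. Let $y\in N'$. Then each $c_j$ is admissible. If $U_j\cap U_k\cap D\ne\emptyset$, the curves $c_j$ and $c_k$ agree on the nondegenerate interval $\sigma(U_j\cap U_k\cap D)$. Since $D$ is connected, all the $c_j$ have the same maximal extension $c=(\alpha,\beta)$. Thus $\chi=\alpha(\sigma)$ and $w=\beta(\sigma)$ on the whole of $D$. It follows that $|[\chi]|\le|[\sigma]|$ and
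\[
[\Theta-\epsilon G]=\int_{\sigma(x')}^{\sigma(\tilde x')}\beta\,(1-\epsilon\alpha')\dd s,\qquad
[\sigma-\epsilon\chi]=\int_{\sigma(x')}^{\sigma(\tilde x')}(1-\epsilon\alpha')\dd s.
\]
Since $1-\epsilon\alpha'\ge0$, we obtain (iii) for $y\in N'$.

By continuity, (iii) and $|[\chi]|\le|[\sigma]|$ hold for all $y\in N$. The latter inequality shows that $\chi=\alpha_y(\sigma)$ with a Lipschitz function $\alpha_y$. The finitely many intervals $\sigma(U_j\cap D)$ cover $\sigma(D)$, and on the $j$th of them $\alpha_y=a_j\circ s_j^{-1}$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.flux}]
For $y\notin Z$ let $x'_+$ and $x'_-$ be a maximum point and a minimum point of $\sigma(\cdot,y)$ on $D$. Set
\[
V(y)=\sigma(x'_+,y)-\sigma(x'_-,y),\qquad H(y)=\Theta(x'_+,y)-\Theta(x'_-,y).
\]
By Lemma \ref{lem.global} these numbers do not depend on the choices made, and they satisfy \eqref{VH}. The function $V$ is locally Lipschitz on $P\setminus Z$. So is $H$, by (iii) with $\epsilon=0$. We set $V=H=0$ on $Z$. Then \eqref{VH} shows that both are continuous on $P$.

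\smallskip
\noindent Step 1 (Smooth functions touching $V$ from below). Fix $y\notin Z$. Let $s_0<\dots<s_n$ be the endpoints of $\sigma(D,y)$ and the corners of $\alpha_y$. Let $\epsilon_i$ be the slope of $\alpha_y$ on $(s_i,s_{i+1})$, and put $\epsilon_{-1}=\epsilon_n=0$ and $\kappa_i=\epsilon_{i-1}-\epsilon_i$. Choose $x'_i\in D$ with $\sigma(x'_i,y)=s_i$. For $0<i<n$ we take $x_i'$ in the interior of $D$, which is possible because the interior is connected and dense in $D$. Then
\begin{equation}\label{locmax}
\sum_i\kappa_i=0,\qquad|\kappa_0|=|\kappa_n|=1,\qquad \kappa_i\chi(\cdot,y)|_D\text{ has a local maximum at }x_i'.
\end{equation}
Keeping these points fixed, define for $\tilde y$ near $y$
\[
L(\tilde y)=\sum_i\kappa_i\chi(x_i',\tilde y),\qquad \Lambda(\tilde y)=\sum_i\kappa_iG(x'_i,\tilde y).
\]
Let $x'_{-1}$ and $x'_{n+1}$ be a minimum point and a maximum point of $\sigma(\cdot,\tilde y)$. Denote by $[\,\cdot\,]_i$ the increment from $x_i'$ to $x'_{i+1}$ at the parameter $\tilde y$. Then
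\[
V-L=\sum_{i=-1}^{n}[\sigma-\epsilon_i\chi]_i,\qquad H-\Lambda=\sum_{i=-1}^{n}[\Theta-\epsilon_iG]_i.
\]
For $\tilde y$ close to $y$ we have $[\sigma]_i\ge0$ for all $i$. By (ii), every term of the first sum is then nonnegative, and it vanishes for $\tilde y=y$. Using (iii), we conclude that near $y$
\begin{equation}\label{touch}
V\ge L,\qquad V(y)=L(y),\qquad |H-\Lambda|\le C(V-L).
\end{equation}

\noindent Step 2 (The inequality outside $Z$). Since $n\le n_0+1$, the numbers $\partial_3^2L(y)$ are locally bounded in $y\in P\setminus Z$. By \eqref{touch}, $V$ is therefore locally semiconvex in $x_3$. In particular, the distribution $\partial_3^2V$ is bounded below by the pointwise second derivative, which exists almost everywhere. So it suffices to check \eqref{flux} at points $y$ where $V$ is differentiable and has a second order expansion in $x_3$.

At such a point \eqref{touch} gives $\partial_tV=\partial_tL$ and $\partial_3^2V\ge\partial_3^2L$. It also gives $V-L=o(|\tilde y-y|)$, and hence $\partial_3H=\partial_3\Lambda$. By \eqref{eq.chi} and $\sum\kappa_i=0$,
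\[
\partial_tV+\partial_3H-\partial_3^2V\le\sum_i\kappa_i\,(\Delta'\chi-u'\cdot\nabla'\chi)(x_i',y).
\]
By \eqref{locmax}, the terms with $x_i'$ in the interior of $D$ are nonpositive. Only $x_0'$ and $x_n'$ can lie on $\partial D$. Since $\Delta'\chi=\partial_2\omega_1-\partial_1\omega_2$, they contribute at most $S$.

\smallskip
\noindent Step 3 (The inequality across $Z$). Let $0\le\phi\in C_0^\infty(P)$ and $\lambda>0$. Put $\vartheta(V)=\min\{1,(V/\lambda-1)_+\}$, and let $\Phi$ be the primitive of $\vartheta$ with $\Phi(0)=0$. The function $\phi\,\vartheta(V)$ is Lipschitz with compact support in $P\setminus Z$. Using it as a test function, we get
\[
\iint\Big(-\Phi(V)(\partial_t\phi+\partial_3^2\phi)-\vartheta(V)H\partial_3\phi+\phi\,\vartheta'(V)\big((\partial_3V)^2-H\partial_3V\big)\Big)\le\iint S\phi .
\]
By \eqref{VH}, the last term on the left is at least $-\phi\,\vartheta'(V)H^2/4\ge-C\lambda\phi$. Letting $\lambda\to0$ proves \eqref{flux}.
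\end{proof}

We shall use the proposition in integrated form. If $0\le\zeta\le1$ is a smooth compactly supported function of $x_3$ and $s<t$, then
\begin{equation}\label{integrated}
\int\zeta\osc_D\chi(t)\dd x_3\le\int\zeta V(s)\dd x_3+\int_s^t\!\!\int\big(V|\zeta''|+|H||\zeta'|+S\zeta\big)\dd x_3\dd\tau .
\end{equation}
By \eqref{VH}, the right-hand side involves $u$, $\omega$ and $\nabla\omega$ only at the initial time, on $\partial D$, and on the support of $\zeta'$.

\section{Liouville type result}\label{sec.liouville}

Throughout this section $u$ satisfies (L1)-(L3), except in Lemma \ref{lem.direction}. It suffices to prove Theorem \ref{thm.1} for the translates $u(t_0+\cdot,\cdot)$ with $t_0<0$. We may therefore assume that $u$ continues slightly beyond $t=0$.

Given $R_k\to\infty$, we put
\[
u_k(t,x)=R_ku(R_k^2t,R_kx).
\]
A subsequence converges to a suitable weak solution $v$, which we call a {\it blow-down limit}; see Section \ref{sec.blowdown}. The proof consists of three lemmas.

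\begin{lem}\label{lem.claim1}
If $\Omega=\R^3$, then $\omega_3\equiv0$ after a fixed rotation. If $\Omega=\R^3_+$, then $\omega_3\equiv0$, and $\omega_2=\partial_2\omega_1=0$ on $\partial\Omega$.
\end{lem}

We can thus write $\omega=\curl(\chi e_3)$. Let $m(t,x_3)$ be the oscillation of $\chi(t,\cdot,x_3)$ over the whole horizontal section of $\Omega$. By our normalization, $|\chi|\le m$.

\begin{lem}\label{lem.claim2}
There is $C_0<\infty$ such that $\int_\R m(t,x_3)\dd x_3\le C_0$ for all $t\le0$.
\end{lem}

\begin{lem}\label{lem.vanish}
Every blow-down limit vanishes in $(-\frac12,0)\times\Omega$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm.1}]
By Lemma \ref{lem.vanish} and fact (K3) below, there are $r,C>0$ such that $|u_k|\le C$ in $(-r^2,0)\times B_r(0)$ for large $k$. This means that $|u|\le C/R_k$ in $(-r^2R_k^2,0)\times B_{rR_k}(0)$. Hence $u\equiv0$.
\end{proof}

\subsection{Blow-down limits and regular shells}\label{sec.blowdown}

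We first list the known results that we use. Suitable weak solutions are understood as in \cite{CKN}, and as in \cite{Se1} near the boundary. A point of $(-\infty,0]\times\overline\Omega$ is {\it regular} if the solution is bounded in a relative neighborhood of it, and {\it singular} otherwise.

\smallskip
\noindent(K1) A bounded mild ancient solution is smooth up to the boundary, and all derivatives of $u$ and $\nabla p$ are bounded in terms of $\sup|u|$ \cite{KNSS,BS}. A bounded mild solution is analytic in $t$ \cite{DZ,DP} and, in the interior, analytic in $x$ \cite{Ka}, with locally uniform estimates. It is therefore jointly analytic in the interior \cite{Br}.

\smallskip
\noindent(K2) Suppose that a sequence of suitable weak solutions satisfies (L2) uniformly. Then a subsequence converges in $L^3_{loc}((-\infty,0]\times\overline\Omega)$ to a suitable weak solution with the same bound, and the normalized pressures converge weakly in $L^{3/2}_{loc}$ \cite{AB1,AB2,BP}.

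\smallskip
\noindent(K3) Near a regular point of such a limit, the solutions with large index are uniformly bounded and converge uniformly. This is the stability of regular points, a consequence of $\varepsilon$-regularity; see \cite{RS}, \cite[Proposition 2.3]{AB1}, and \cite{Se1}, \cite[Proposition A.5]{AB2} for the boundary.

\smallskip
\noindent(K4) The singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure \cite{CKN,Se1}. Near interior regular points the solution is analytic in $x$ \cite{Ka}.

\smallskip
\noindent(K5) In an interior cylinder, bounds for $u$ in $L^\infty$ and for $\nabla u$ in $L^2$ give bounds for $\nabla u$, $\nabla\omega$ and a H\"older norm of $\omega$ in any smaller concentric cylinder with the same final time \cite{Sr}.

\smallskip
\noindent(K6) Let $f$ be bounded and continuous on $[t_0,0]\times\{x_3>z_0\}$, with $\partial_tf,\nabla^2f\in L^2_{loc}$. If $|\partial_tf-\Delta f|\le C(|f|+|\nabla f|)$ and $f(0,\cdot)=0$, then $f\equiv0$ \cite{ESS}.
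\smallskip

Condition (L2) is scale invariant, so (K2) provides a blow-down limit $v$ along a subsequence of any $R_k\to\infty$. By (K4), the singular set of $v$ is mapped to a null set by each of the functions $t$, $|x|$, $|x'|$ and $|x_3|$. We can therefore choose $a,c,\tau>0$ such that $v$ has no singular point on
\[
\{|x|=a\}\cup\{|x'|=a\}\cup\{|x_3|=c\}\cup\{t=-\tau\}.
\]
We call these sets {\it regular shells}. By (K3), the $u_k$ are uniformly bounded and converge uniformly near every compact part of them.

\subsection{Reduction to horizontal vorticity: proof of Lemma \ref{lem.claim1}}

In the whole space we must show that the plane of the vorticity cannot turn.

\begin{lem}\label{lem.direction}
Let $u$ be a bounded mild solution in $J\times\R^3$, where $J$ is an open interval. Assume that for each $t\in J$ the field $\omega(t,\cdot)$ takes values in a plane through the origin, and that
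\[
\liminf_{r\to\infty}\ \max_{|x|=r}|\nabla u(t,x)|=0.
\]
Then $\omega\cdot e\equiv0$ for a constant unit vector $e$.
\end{lem}

\begin{proof}
The matrix $\int_{|x|<1}\omega\otimes\omega\dd x$ is singular and analytic in $t$. On some interval its rank is constant, and there its kernel contains an analytic unit vector $e(t)$. By spatial analyticity, $\omega(t,\cdot)\cdot e(t)\equiv0$. If $e$ is constant on this interval, time analyticity finishes the proof. Otherwise $\dot e\ne0$ on a smaller interval. We show that $\omega$ vanishes there, so that $\omega\equiv0$ by time analyticity.

Fix such a time, and choose coordinates with $e=e_3$ and $\dot e=\kappa e_1$, $\kappa>0$. Differentiating $\omega\cdot e=0$ and using the vorticity equation, we find
\[
\omega\cdot\nabla g=0,\qquad g=u_3+\kappa x_1 .
\]
On a fixed horizontal plane write $\omega=(\partial_2\chi,-\partial_1\chi,0)$. Then $dg\wedge d\chi=0$. For $\psi\in C_0^\infty(-1,1)$ the form $\psi(g)\,d\chi$ is closed and is supported in the strip $|x_1|<\ell:=(1+\|u\|_\infty)/\kappa$.

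Take $r_k\to\infty$ with $\max_{|x|=r_k}|\nabla u|\to0$. Let $\Gamma_k$ be the arc $\{|x|=r_k,\ |x_1|\le\ell,\ x_2>0\}$ in our plane. The integral $\int_{\Gamma_k}\psi(g)\,d\chi$ is independent of $k$ by the Stokes theorem, and it tends to zero. So it is zero for all $\psi$. For large $k$ the function $g$ has a nonvanishing derivative along $\Gamma_k$, and its range there contains $(-1,1)$. Hence $\chi$ is constant on the subarc where $|g|<1$. Near a point of this subarc $\chi$ is a function of $g$, so $\chi$ is constant on an open subset of the plane. By analyticity $\omega$ vanishes on the plane, which was arbitrary.
\end{proof}

If $\Omega=\R^3$, then (K5), applied to $u_k$ near the shell $|x|=a$, gives $|\nabla u(t,x)|\le CR_k^{-2}$ on $|x|=aR_k$ for each fixed $t$ and large $k$. Thus Lemma \ref{lem.direction} proves Lemma \ref{lem.claim1} in the whole space. Now let $\Omega=\R^3_+$.

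\smallskip
\noindent Step 1 (Vanishing of $\omega_3$). By time translation it is enough to consider $t=0$. Put
\[
\varrho^2=x_1^2+(x_2+1)^2,\qquad\varphi=(x_2+1)/\varrho^2,\qquad\varphi^*=x_1/\varrho^2 .
\]
Then $\curl(\varphi e_3)=-\nabla\varphi^*$. Let $\zeta_R$ be a standard cut-off, equal to one for $|x|\le R$ and supported in $|x|\le2R$. We integrate by parts, using $\omega_3\ge0$, \eqref{noslip} and $\div u=0$. For $R\ge2$ this gives
\begin{align*}
\int_{B_R(0)}\omega_3\varphi&\le\int_\Omega u\cdot\big(\varphi^*\nabla\zeta_R+\varphi\curl(\zeta_Re_3)\big)\\
&\le\frac CR\Big(\int_{B_{2R}(0)}|u|^2\Big)^{\frac12}\Big(\int_{B_{2R}(0)}\varrho^{-2}\Big)^{\frac12}\le C\sqrt{\log R},
\end{align*}
where (L2) was used in the last step. Since the bound is $o(\log R)$, there are $R_k\to\infty$ such that the integral of $\omega_3\varphi$ over $\{R_k/k<|x|<kR_k\}$ tends to zero. After rescaling, this implies that $(\curl u_k)_3(0,\cdot)\to0$ in $L^1$ on compact subsets of the open half space.

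Take a blow-down limit $v$ along this sequence. Let $\Gamma(z)$ be the circulation of $v(0,\cdot)$ along the half circle $\{|x'|=a,\ x_2\ge0,\ x_3=z\}$. It is continuous in $z$, because the half circle lies on a regular shell. For almost every $z$ there is no singular point with $x_3=z$. Near the corresponding closed half disc, $v(0,\cdot)$ is continuous, vanishes on the wall, and satisfies $\partial_1v_2-\partial_2v_1=0$. Hence $\Gamma(z)=0$ for almost every $z$, and so $\Gamma(0)=0$.

Now fix $z_0$. The integral of $\omega_3(0,\cdot,z_0)$ over the half disc of radius $aR_k$ equals the circulation of $u_k(0,\cdot)$ along the half circle at height $z_0/R_k$. It therefore tends to $\Gamma(0)=0$. Since $\omega_3\ge0$, we get $\omega_3(0,\cdot,z_0)=0$.

\smallskip
\noindent Step 2 (Vorticity boundary condition). On the wall the tangential derivatives of $u$ vanish. So $\omega_2=0$, $\partial_2u_2=0$ and $\nabla p=\partial_2^2u$ there. By Step 1, $\partial_2u_1\equiv\partial_1u_2$. Hence on the wall
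\[
\partial_1p=\partial_1\partial_2u_2=0,\qquad\partial_3p=\partial_2^2u_3=\partial_2\omega_1 .
\]
It follows that $\partial_2\omega_1(t,x_1,0,x_3)$ is independent of $x_1$. Fix $t$ and $x_3$. For large $k$ we have $|u(t,\cdot)|\le C/R_k$ on $B_1((aR_k,0,x_3))$. By (K1) and interpolation, $\nabla^2u(t,aR_k,0,x_3)\to0$. Thus $\partial_2\omega_1=0$ on the wall. \qed

\subsection{The critical bound: proof of Lemma \ref{lem.claim2}}

We first note that, by Lemma \ref{lem.claim1}, (K5) also holds at the wall. Let $\tilde u$ be the extension of $u$ to $\R^3$ in which $u_1,u_3$ are odd and $u_2$ is even in $x_2$. Put $\tilde\omega=\curl\tilde u$ and $b=(\sgn x_2)\tilde u$. For $x_2<0$ the field $b$ is the mirror image of $u$, and $\tilde\omega=-\curl b$. Moreover $\tilde\omega_1$ is even, $\tilde\omega_2$ is odd and $\tilde\omega_3=0$. By the boundary conditions, $\tilde u$ and $\tilde\omega$ are of class $C^1$ across the wall. Hence, in all of $\R^3$,
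\begin{equation}\label{reflected}
\partial_t\tilde\omega-\Delta\tilde\omega=\sum_j\partial_j(\tilde\omega_jb-b_j\tilde\omega),\qquad\curl\tilde u=\tilde\omega,\qquad\div\tilde u=0 .
\end{equation}
This system passes to the extension $\tilde v$ of a blow-down limit.

Serrin's bootstrap applies to \eqref{reflected}. Suppose that $\tilde u$ is bounded and $\tilde\omega\in L^2$ in a cylinder. Local estimates for the heat equation show that $\tilde\omega$ is bounded and H\"older continuous. The last two equations then bound $\nabla\tilde u$. Since $\tilde u=0$ on the wall, $b$ is Lipschitz in $x$, and the first equation bounds $\nabla\tilde\omega$. So (K5) holds for $u_k$ and $v$ at boundary points as well. When $\Omega=\R^3$ we simply put $\tilde v=v$.

Fix a blow-down limit and its regular shells. We now know that $u_k$, $\omega_k=\curl u_k$ and $\nabla\omega_k$ are bounded, uniformly for large $k$, near the parabolic boundary of
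\[
[-\tau,0]\times\{x\in\overline\Omega:|x'|\le a,\ |x_3|\le c\}.
\]
Choose $\zeta\in C_0^\infty(-c,c)$ equal to one on $[-c',c']$, with $c'$ so close to $c$ that these bounds hold for $c'\le|x_3|\le c$. By (K1) we may apply \eqref{integrated} to $u_k$, with $s=-\tau$ and $\chi_k=R_k\chi(R_k^2t,R_kx)$.

In the whole space we take $D=\{|x'|\le a\}$. In the half space we take $D=\{|x'|\le a,\ x_2\ge\varepsilon\}$ and let $\varepsilon\to0$ for fixed $k$. The contribution of the flat side to $S$ tends to zero, since $u$ and $\partial_2\omega_1-\partial_1\omega_2$ vanish on the wall. In both cases
\[
\int_{-c'}^{c'}\osc_{|x'|\le a}\chi_k(t,\cdot,x_3)\dd x_3\le C_0,\qquad-\tau\le t\le0,
\]
with $C_0$ independent of $k$. This integral is scale invariant. Returning to $u$ and letting $k\to\infty$ proves the lemma. \qed

\subsection{Backward uniqueness: proof of Lemma \ref{lem.vanish}}

We use the following observation twice. Let $g\in H^1_{loc}(\overline\Omega)$ be divergence free and curl free, vanish on $\partial\Omega$, and satisfy $\int_{B_r(0)}|g|^2\le Cr$ for all $r$. Then $g=0$. Indeed, its extension by zero is harmonic in $\R^3$, and the mean value property applies.

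\smallskip
\noindent Step 1 (Boundedness for large $x_3$). Let $m_k(t,x_3)=R_km(R_k^2t,R_kx_3)$. By Lemma \ref{lem.claim2}, the measures $\big(\int_{-2}^0m_k\dd t\big)\dd x_3$ have mass at most $2C_0$. A subsequence converges vaguely to a finite measure $\mu$ on $\R$. Let $\phi$ be a test field in $(-2,0)\times\Omega$, supported where $|x-\bar x|\le\ell$. Since $\omega_k=\curl(\chi_ke_3)$ and $|\chi_k|\le m_k$, we obtain
\begin{equation}\label{tail}
\Big|\iint\curl v\cdot\phi\Big|\le C\ell^2\|\nabla\phi\|_\infty\,\mu([\bar x_3-\ell,\bar x_3+\ell]).
\end{equation}
The last factor tends to zero as $\bar x_3\to\infty$.

We claim that $v$ is bounded in $(-1,0)\times\{x\in\Omega:x_3>z_0\}$ for some $z_0>0$. Otherwise there are points $x^{(j)}$ with $x^{(j)}_3\to\infty$ such that the supremum of $|v|$ over $(-1,0)\times B_1(x^{(j)})$ tends to infinity. Translate $v$ by $x^{(j)}$, or by the projection of $x^{(j)}$ to the wall if the distances to the wall stay bounded. By (K2), a subsequence of the translates converges to a solution in $\R^3$ or $\R^3_+$ which satisfies (L2). By \eqref{tail} this limit is curl free for $-2<t<0$, and so it is zero there. Now (K3) bounds the translates locally uniformly. This contradiction proves the claim.

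\smallskip
\noindent Step 2 (Conclusion). Increase $z_0$ by one. By (K5), $\tilde v$, $\nabla\tilde v$ and $\nabla\curl\tilde v$ are bounded in $[-\frac12,0]\times\{x\in\R^3:x_3>z_0\}$. The vorticity equation, in the form \eqref{reflected} if $\Omega=\R^3_+$, shows that $f=\curl\tilde v$ has the regularity required in (K6) and satisfies
\[
|\partial_tf-\Delta f|\le C(|f|+|\nabla f|)
\]
in this region. By (K3) and (K5), $\omega_k(0,\cdot)\to f(0,\cdot)$ locally uniformly in $\Omega\cap\{x_3>z_0\}$. On the other hand, Lemma \ref{lem.claim2} gives
\[
\int_{z_0}^\infty m_k(0,x_3)\dd x_3=\int_{z_0R_k}^\infty m(0,x_3)\dd x_3\to0 .
\]
So $\omega_k(0,\cdot)\to0$ there in the sense of distributions. Hence $f(0,\cdot)=0$ for $x_3>z_0$, and (K6) shows that $f=0$ in the whole region.

By (K4), for almost every $t\in(-\frac12,0)$ there is no singular point at time $t$, and $v(t,\cdot)$ is analytic in $\Omega$. For such $t$ it is curl free in all of $\Omega$, and therefore zero. \qed

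\section{Application to regularity criteria}\label{sec.criterion}

\begin{proof}[Proof of Theorem \ref{thm.2}]
Step 1 (Blow-up limit). Suppose that $u$ satisfies \eqref{typeI} and (a) or (b) with some $\delta>0$, but is unbounded. Choose $t_k\uparrow T$ and $x_k\in\Omega$ such that
\[
\lambda_k^{-1}:=\sup_{(0,t_k]\times\Omega}|u|\le2|u(t_k,x_k)|,\qquad\lambda_k\to0 .
\]
Consider the mild solutions $\lambda_ku(t_k+\lambda_k^2t,x_k+\lambda_kx)$, which are bounded by one for $t\le0$. We use the compactness of uniformly bounded mild solutions \cite{KNSS}, \cite{SS}, \cite[Section 4]{GHM}. A subsequence converges locally uniformly to a mild ancient solution $\bar u$, in $\R^3$ or in a translate of $\R^3_+$, with
\begin{equation}\label{class}
|\bar u|\le1,\qquad|\bar u(0,0)|\ge\tfrac12,\qquad\sup_Q\mathcal E(Q)\le M .
\end{equation}
The last bound follows from \eqref{typeI} by lower semicontinuity. By (K5), the vorticities converge locally uniformly in the interior to $\bar\omega=\curl\bar u$.

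\smallskip
\noindent Step 2 (The vorticity of the limit). Assume (a). The $L^sL^q$ norm of $\lambda_k^2g(t_k+\lambda_k^2t,x_k+\lambda_kx)$ over $-\ell<t<0$ equals that of $g$ over $(t_k-\lambda_k^2\ell,t_k)$. It tends to zero because $s<\infty$. Hence
\begin{equation}\label{lim.a}
|\bar\omega_3|\le\delta|\bar\omega| .
\end{equation}
Assume (b). Three points at which $\bar\omega(t,\cdot)\ne0$ correspond, for large $k$, to points at mutual distance less than $\rho$ at which $|\omega|>d$. Hence, for all $t<0$ and $x,y,z\in\R^3$,
\begin{equation}\label{lim.b}
\big|\det\big(\bar\omega(t,x),\bar\omega(t,y),\bar\omega(t,z)\big)\big|\le\delta\,|\bar\omega(t,x)|\,|\bar\omega(t,y)|\,|\bar\omega(t,z)| .
\end{equation}

\noindent Step 3 (Choice of $\delta$). Suppose that the theorem fails for some $M$. Then there are $\delta_n\to0$ and mild ancient solutions satisfying \eqref{class}, together with \eqref{lim.a} or \eqref{lim.b} for $\delta=\delta_n$. By the same compactness, we obtain a mild ancient solution satisfying \eqref{class}, together with \eqref{lim.a} or \eqref{lim.b} for $\delta=0$. After a translation it satisfies (L1)-(L3), so it vanishes by Theorem \ref{thm.1}. This contradicts \eqref{class}.
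\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.3}]
For each $t\in(0,T)$ the field $u(t,\cdot)$ lies in $L^2$ and has bounded derivatives, so $\nabla u(t,x)\to0$ as $|x|\to\infty$. By Lemma \ref{lem.direction} and time analyticity, we may assume that $\omega_3\equiv0$.

The solution is suitable and has finite energy up to time $T$. By the $\varepsilon$-regularity theorem \cite{CKN} and (K5), $\omega$ is bounded in $(T/2,T)\times\{|x|>R\}$ for some $R$. By (K4), each point of $\R^3$ is the center of a spatial cylinder, with vertical axis, whose boundary contains no singular point at time $T$. We apply (K5) and \eqref{integrated} with $s=T/2$. This shows that near each point $\omega=\curl(\chi e_3)$, where $\chi$ is bounded in $L^1_{x_3}L^\infty_{x'}$ uniformly for $T/2<t<T$. A finite partition of unity now gives
\[
\omega=\curl(Xe_3)+Y+W,
\]
where $X$ and $Y$ are bounded in $L^1_{x_3}L^\infty_{x'}$ and $W$ is bounded in $L^\infty$, uniformly for $T/2<t<T$.

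The heat semigroup satisfies
\[
\|\nabla^je^{s\Delta}X\|_\infty\le Cs^{-(j+1)/2}\|X\|_{L^1_{x_3}L^\infty_{x'}}.
\]
Hence $\|e^{s\Delta}\omega(t)\|_\infty\le C/s$ for $s\le1$. For $s\ge1$ the same bound follows from the energy inequality. Since
\[
e^{s\Delta}u=\int_s^\infty\curl e^{s'\Delta}\omega\dd s',
\]
we obtain $\|e^{s\Delta}u(t)\|_\infty\le Cs^{-1/2}$ for all $s>0$. In other words, $u\in L^\infty(T/2,T;\dot B^{-1}_{\infty,\infty})$.

Seregin and Zhou \cite{SZ} proved that a suitable weak solution in this class has bounded scaled energies. Their bound depends on the center of the cylinder only through the local velocity and pressure norms at a fixed scale. For a finite energy solution it is therefore uniform. Since $u$ is bounded before any $T'<T$, \eqref{typeI} holds for some $M$. Theorem \ref{thm.2}(a) with $g=0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB1} D. Albritton and T. Barker, On local Type I singularities of the Navier-Stokes equations and Liouville theorems, J. Math. Fluid Mech. 21 (2019); arXiv:1811.00502.

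\bibitem{AB2} D. Albritton and T. Barker, Localised necessary conditions for singularity formation in the Navier-Stokes equations with curved boundary, J. Differential Equations 269 (2020).

\bibitem{BP} T. Barker and C. Prange, Scale-invariant estimates and vorticity alignment for Navier-Stokes in the half-space with no-slip boundary conditions, Arch. Ration. Mech. Anal. 235 (2020); arXiv:1906.08225.

\bibitem{BS} T. Barker and G. Seregin, Ancient solutions to Navier-Stokes equations in half space, J. Math. Fluid Mech. 17 (2015); arXiv:1503.07428.

\bibitem{Br} F. E. Browder, Real analytic functions on product spaces and separate analyticity, Canad. J. Math. 13 (1961).

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982).

\bibitem{CC} D. Chae and H.-J. Choe, Regularity of solutions to the Navier-Stokes equation, Electron. J. Differential Equations (1999), No. 5.

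\bibitem{CF} P. Constantin and C. Fefferman, Direction of vorticity and the problem of global regularity for the Navier-Stokes equations, Indiana Univ. Math. J. 42 (1993).

\bibitem{DP} H. Dong and X. Pan, Time analyticity for inhomogeneous parabolic equations and the Navier-Stokes equations in the half space, arXiv:2003.12915.

\bibitem{DZ} H. Dong and Q. S. Zhang, Time analyticity for the heat equation and Navier-Stokes equations, J. Funct. Anal. 279 (2020); arXiv:1907.01687.

\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, Russian Math. Surveys 58 (2003).

\bibitem{GS} Th. Gallay and V. \v Sver\'ak, Remarks on the Cauchy problem for the axisymmetric Navier-Stokes equations, Confluentes Math. 7 (2015).

\bibitem{GHM} Y. Giga, P.-Y. Hsu and Y. Maekawa, A Liouville theorem for the planer Navier-Stokes equations with the no-slip boundary condition and its application to a geometric regularity criterion, Comm. Partial Differential Equations 39 (2014).

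\bibitem{GM} Y. Giga and H. Miura, On vorticity directions near singularities for the Navier-Stokes flows with infinite energy, Comm. Math. Phys. 303 (2011).

\bibitem{Ka} C. Kahane, On the spatial analyticity of solutions of the Navier-Stokes equations, Arch. Rational Mech. Anal. 35 (1969).

\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin and V. \v Sver\'ak, Liouville theorems for the Navier-Stokes equations and applications, Acta Math. 203 (2009).

\bibitem{LRT} Z. Lei, X. Ren and G. Tian, A geometric characterization of potential Navier-Stokes singularities, arXiv:2501.08976.

\bibitem{MM} J.-F. Mattei and R. Moussu, Holonomie et int\'egrales premi\`eres, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem{NP} J. Neustupa and P. Penel, Regularity of a weak solution to the Navier-Stokes equations via one component of a spectral projection of vorticity, SIAM J. Math. Anal. 46 (2014); arXiv:1207.3692.

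\bibitem{RS} W. Rusin and V. \v Sver\'ak, Minimal initial data for potential Navier-Stokes singularities, J. Funct. Anal. 260 (2011).

\bibitem{Se1} G. Seregin, Local regularity of suitable weak solutions to the Navier-Stokes equations near the boundary, J. Math. Fluid Mech. 4 (2002).

\bibitem{Se2} G. Seregin, Liouville theorem for 2D Navier-Stokes equations in half space, arXiv:1310.1494.

\bibitem{SS} G. Seregin and V. \v Sver\'ak, Rescalings at possible singularities of Navier-Stokes equations in half space, arXiv:1302.0141.

\bibitem{SZ} G. Seregin and D. Zhou, Regularity of solutions to the Navier-Stokes equations in $\dot B^{-1}_{\infty,\infty}$, arXiv:1802.03600.

\bibitem{Sr} J. Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, Arch. Rational Mech. Anal. 9 (1962).

\end{thebibliography}

\end{document}
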